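\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\a{{\mathfrak a}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cR{{\mathcal R}}
\def\add{\operatorname{add}}
\def\Cl{\operatorname{Cl}}
\def\dv{\operatorname{div}}
\def\End{\operatorname{End}}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\id{\operatorname{id}}
\def\Pic{\operatorname{Pic}}
\def\Proj{\operatorname{Proj}}
\def\rad{\operatorname{rad}}
\def\rank{\operatorname{rank}}
\def\Spec{\operatorname{Spec}}
\def\Tr{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
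\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{cl}{Claim}
\numberwithin{equation}{section}

\title[Cox rings and finite F-representation type]{Cox rings and fundamental groups of rings with finite F-representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A normal ring with finite F-representation type need be neither F-pure nor Cohen-Macaulay. We prove that it nevertheless has two basic finiteness properties of log terminal singularities, in every dimension and every prime characteristic.
First, the multi-symbolic Rees algebra of any finite set of Weil divisors is finitely generated. In particular, a normal projective variety having a section ring with finite F-representation type has a finitely generated class group and Cox ring.
Second, the local \'etale fundamental group of the regular locus is finite, with a sharp bound on its order.
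We deduce that a normal complex surface singularity is log terminal if and only if a dense set of its reductions to positive characteristic have finite F-representation type.
An appendix treats the rationality of F-jumping exponents.
\end{abstract}

\maketitle

\section*{Introduction}
A ring $R$ of characteristic $p>0$ has finite F-representation type (FFRT) if all its Frobenius push-forwards are built from finitely many modules. The notion is due to Smith and Van den Bergh \cite{SV}, and it has strong algebraic consequences. Yao \cite{Yao} showed that it makes tight closure commute with localization. Takagi and Takahashi \cite{TT} derived from it finiteness theorems for $D$-modules, local cohomology and F-jumping exponents, which were extended in \cite{DQ,HN,JNQ}.

Its geometric meaning has been much less clear. The standard examples, such as invariants of linearly reductive groups \cite{SV} and cones over Grassmannians of two-planes \cite{RSV}, resemble log terminal singularities. However, $k[x,y,z]/(x^2+y^3+z^7)$ has FFRT when $p=2,3,7$ \cite{Sh}, although it is not log canonical, and there are normal rings with FFRT which are not Cohen-Macaulay \cite{SW}. Geometric restrictions are known in special situations. Hara and Ohkawa \cite{HO} treated graded rings of dimension two, and Mallory \cite{Mal} excluded cones over many varieties whose tangent bundle lacks positivity. Achinger \cite{Ac} proved that a smooth projective variety is toric if the Frobenius push-forward of every line bundle splits into line bundles. In this paper we obtain restrictions valid for all normal rings with FFRT. We make no assumption of F-regularity or F-purity.

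The first restriction concerns divisors. For Weil divisors $D_1,\dots,D_r$ on a normal domain $R$, consider the algebra
$$\cR(D_1,\dots,D_r)=\bigoplus_{u\in\Z^r}R(u_1D_1+\dots+u_rD_r).$$
For log terminal singularities in characteristic zero, it is finitely generated by the minimal model program \cite{BCHM}. Our main result is that \emph{it is finitely generated whenever $R$ has FFRT} (Theorem \ref{cox}). If $R$ is local, then moreover $\Cl(R)$ has finite rank (Theorem \ref{class}), so that $R$ has a small $\Q$-factorialization and only finitely many small projective modifications (Corollary \ref{small}). If $R$ is graded over an algebraically closed field, then $\Proj R$ has a finitely generated class group and Cox ring (Theorem \ref{mds}). Thus \emph{a $\Q$-factorial projective variety having a section ring with FFRT is a Mori dream space}.

The proof uses neither resolution of singularities nor vanishing theorems. FFRT provides finitely many $p$-linear operators which produce the sections of $p^eD$ from those of $D$. The matrices of these operators transform according to a rational representation of $\GL_n$, so invariant theory gives finite generation for one divisor. To pass to several divisors, we count Frobenius summands and show that only finitely many walls can occur.

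The second restriction concerns coverings. If $R$ is a complete normal local domain with FFRT and algebraically closed residue field, then \emph{the \'etale fundamental group of its regular locus is finite}. Its order is at most the sum of the squares of the ranks of the indecomposable Frobenius summands (Theorem \ref{pi1}). Finiteness of local \'etale fundamental groups was proved by Xu \cite{Xu} for log terminal singularities, and by Carvajal-Rojas, Schwede and Tucker \cite{CST} for strongly F-regular rings.

In dimension two, these methods identify the characteristic zero counterpart of FFRT. A normal complex surface singularity is log terminal if and only if a dense set of its reductions have FFRT (Theorem \ref{surface}). The graded case is due to Hara and Ohkawa \cite{HO}, who thereby answered a question of Brenner recorded in \cite{TT}.

In the appendix, we deduce that the F-jumping exponents of every nonzero ideal in a normal domain with FFRT are rational and discrete.

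\section{Modules with finite F-representation type}
Unless otherwise stated, $R$ denotes a Noetherian F-finite normal domain of characteristic $p>0$, with fraction field $K$. By a theorem of Kunz, $R$ is excellent. For an $R$-module $N$, we write ${}^e\!N$ for its restriction of scalars along the $e$-th iterate of Frobenius. We write $\add N$ for the class of direct summands of finite direct sums of copies of $N$. The Jacobson radical of a ring $\Lambda$ is denoted by $\rad\Lambda$.

A \emph{divisor} is an integral Weil divisor $D=\sum d_\p\p$, and we put $|D|=\sum|d_\p|\p$. Let $N$ be a finitely generated $R$-module with image $\overline N$ in $N_K=N\otimes_RK$. We set
$$N(D)=\bigcap_{\operatorname{ht}\p=1}(\p R_\p)^{-d_\p}\overline N_\p\subseteq N_K .$$
This is an additive functor with values in reflexive modules, and $N(0)$ is the reflexive hull of $N$. One checks at height one primes that
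\begin{equation}\label{twist}
N(D)(E)=N(D+E),\quad N(D+\dv g)=g^{-1}N(D),\quad ({}^e\!N)(D)={}^e(N(p^eD)).
\end{equation}
The determinant class of $N(D)$ in $\Cl(R)$ is that of $N(0)$ plus $(\rank N)[D]$.

It is convenient to work with a condition weaker than FFRT.

\begin{defn}[cf.\ \cite{SV,Yao}]
(i) A finitely generated $R$-module $N$ has \emph{FFRT} if there is a finitely generated module $L$ such that ${}^e\!N\in\add L$ for all $e\ge0$. The ring $R$ has FFRT if it does so as a module over itself.

(ii) We say that $R$ is \emph{weakly FFRT} if its completion at each maximal ideal has a module of positive rank with FFRT.
\end{defn}

A ring with finite (graded) F-representation type in the sense of \cite{TT} has FFRT in the above sense.

\begin{rem}\label{basic}
(1) If $R'$ is a localization of $R$, or if $R$ is local and $R'$ is its completion or strict henselization, then ${}^e\!N\otimes_RR'\cong{}^e(N\otimes_RR')$. Hence $R$ is weakly FFRT as soon as it has a module of positive rank with FFRT.

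(2) If $R\subseteq R'$ is a finite extension and $R'$ has FFRT, then $R'$ has FFRT as an $R$-module. So $R$ is weakly FFRT.

(3) Let $R\subseteq R'$ be a finite extension of normal domains which is \'etale in codimension one. Let $N_{R'}$ be the reflexive hull of $N\otimes_RR'$. The map $x\otimes a\mapsto x\otimes a^{p^e}$ induces a natural isomorphism $({}^e\!N)_{R'}\cong{}^e(N_{R'})$, because it does so on the \'etale locus. Thus, if $N$ has FFRT, so does the $R'$-module $N_{R'}$.
\end{rem}

\begin{defn}
An element $c\in R$ \emph{splits on a module $W$ at level $e$} if there are $R$-linear maps $\alpha:W\to{}^eW$ and $\beta:{}^eW\to W$ such that $\beta c\alpha=\id_W$. Here $c$ denotes multiplication by $c$ on $W$, viewed as an endomorphism of ${}^eW$.
\end{defn}

Suppose that $\beta c\alpha=\id$ at level $e$ and $\beta'c'\alpha'=\id$ at level $e'$. Since $\alpha'c=c^{p^{e'}}\alpha'$, the maps $\alpha'\alpha$ and $\beta\beta'$ show that
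\begin{equation}\label{compose}
c^{p^{e'}}c'\text{ splits on $W$ at level }e+e'.
\end{equation}

The next proposition is our substitute for strong F-regularity. The use of the radical in its proof goes back to \cite{SV}. Compare also Yao's F-contributors \cite{Yao}.

\begin{prop}\label{MW}
Let $(R,\m)$ be complete local and weakly FFRT. Then there are pairwise non-isomorphic indecomposable reflexive modules $M_1,\dots,M_s$, with $s\ge1$, such that $M=\bigoplus_iM_i$ and $W=M_1$ have the following properties.
\begin{enumerate}
\item ${}^e\!M\in\add M$ for all $e\ge0$.
\item Every nonzero $c\in R$ splits on $W$ at some level.
\end{enumerate}
If $R$ has FFRT, the $M_i$ can be chosen among the direct summands of the modules ${}^e\!R$.
\end{prop}

\begin{proof}
Let $N$ be a module of positive rank with FFRT, and take $N=R$ if $R$ has FFRT. By \eqref{twist}, we may replace $N$ by its reflexive hull. By the Krull-Schmidt theorem, the indecomposable summands of the ${}^e\!N$ form a finite set of isomorphism classes. This set is closed under passing from $U$ to the indecomposable summands of ${}^1U$. Let $\{M_1,\dots,M_s\}$ be a minimal nonempty subset with the same closure property. Then (1) holds. By minimality, for each $i$ the module $W$ is a summand of ${}^a\!M_i$ for some $a\ge0$.

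The algebra $\Lambda=\End_R(M)$ is finite over $R$, so $(\rad\Lambda)^l\subseteq\m\Lambda$ for some $l$. If $P\in\add M$, then $\End_R(P)=\epsilon\operatorname{Mat}_j(\Lambda)\epsilon$ for some $j$ and some idempotent $\epsilon$, and its radical is $\epsilon\operatorname{Mat}_j(\rad\Lambda)\epsilon$. Therefore
$$(\rad\End_R(P))^l\,P\subseteq\m P,$$
with $l$ independent of $P$.

Let $c\neq0$. If $c\in\rad\End_R({}^eW)$, then $c^lW\subseteq\m^{[p^e]}W$. This fails for large $e$ by Krull's intersection theorem. Fix such an $e$ and decompose ${}^eW$ into indecomposable modules. Since $c$ is not in the radical, one of its matrix entries is an isomorphism. So the identity of some $M_i$ factors through $c:{}^eW\to{}^eW$. Applying ${}^a(-)$, we see that the identity of ${}^a\!M_i$ factors through $c:{}^{a+e}W\to{}^{a+e}W$. For suitable $a$, the same is then true of the identity of $W$.
\end{proof}

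\begin{rem}
If $\beta c\alpha=\id_W$, then $a\mapsto\operatorname{trace}(\beta a\alpha)$ is an $R$-linear map ${}^e\!R\to R$ sending $c$ to $\rank W$. Any $M_i$ can serve as $W$. Hence $R$ is strongly F-regular unless $p$ divides the ranks of all the $M_i$.
\end{rem}

\section{The symbolic Rees algebra of a divisor}
In this section, we prove finite generation for a single divisor. We use the theorem of Nagata \cite{Na} and Haboush \cite{Hab}: the polynomial invariants of a finite-dimensional rational representation of a reductive group form a finitely generated algebra. Invariants commute with field extensions, so this applies to the group scheme $\GL_n$ over $\F_p$.

\begin{thm}\label{single}
Let $R$ be complete local and weakly FFRT. Then for every divisor $D$, the $R$-algebra
$$S=\bigoplus_{j\ge0}R(jD)t^j\subseteq K[t]$$
is finitely generated.
\end{thm}

\begin{proof}
Let $M$ be as in Proposition \ref{MW}, and put $n=\rank M$. Since ${}^1\!M\in\add M$, there are finitely many $R$-linear maps $\alpha_a:M\to{}^1\!M$ and $\beta_a:{}^1\!M\to M$ with $\sum_a\alpha_a\beta_a=\id$. We regard them as additive maps on $M_K$, so that $\alpha_a(fx)=f^p\alpha_a(x)$ for $f\in K$. For every divisor $E$, \eqref{twist} gives $\alpha_a(M(E))\subseteq M(pE)$ and $\beta_a(M(pE))\subseteq M(E)$. Consequently
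$$M(pE)=\sum_a\alpha_a(M(E)).$$
Let $x_1,\dots,x_m$ generate $M(D)$. By induction on $e$, the $R$-module $M(p^eD)$ is generated by the elements $\alpha_{a_1}\cdots\alpha_{a_e}(x_i)$.

Choose $\lambda\in\Hom_R(M,R)$ and $y\in M$ such that $c=\lambda(y)\ne0$.

\begin{cl}
There is a finitely generated $R$-subalgebra $T\subseteq S$ which contains $cR(qD)t^q$ for all $q=p^e$, $e\ge0$.
\end{cl}

\begin{proof}[Proof of Claim]
Choose a basis of $M_K$. Then $x_i$ is a column vector, $\lambda$ is a row vector, and $\alpha_a(x)=P_ax^{[p]}$ for an $n\times n$ matrix $P_a$. Here $[p]$ denotes the entrywise $p$-th power. A change of basis $g\in\GL_n(K)$ acts on these data by
\begin{equation}\label{action}
P_a\mapsto gP_a(g^{[p]})^{-1},\qquad x_i\mapsto gx_i,\qquad\lambda\mapsto\lambda g^{-1}.
\end{equation}
Since $g\mapsto g^{[p]}$ is a homomorphism of algebraic groups, \eqref{action} defines a rational representation of $\GL_n$ over $\F_p$. Its ring of polynomial invariants $I$ is finitely generated. It is graded by the total degree in the entries of the $x_i$.

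Let $\Phi\in I$ be homogeneous of degree $j$. Its value $\Phi(P,x,\lambda)\in K$ on our data does not depend on the basis. For a height one prime $\p$, compute this value in an $R_\p$-basis of the free module $M_\p$. The entries of the $P_a$ and of $\lambda$ then lie in $R_\p$, and those of the $x_i$ lie in $R(D)_\p$. So the value lies in $R(jD)_\p$ for all $\p$, and hence in $R(jD)$. We obtain a ring homomorphism
$$I\to S,\qquad\Phi\mapsto\Phi(P,x,\lambda)t^j .$$
Let $T$ be the $R$-algebra generated by its image.

The expression
$$\lambda(\alpha_{a_1}\cdots\alpha_{a_e}(x_i))=\lambda\,P_{a_1}P_{a_2}^{[p]}\cdots P_{a_e}^{[p^{e-1}]}x_i^{[p^e]}$$
is invariant under \eqref{action} and has degree $q=p^e$. Thus $T$ contains $\lambda(M(qD))t^q$. Since $R(qD)y\subseteq M(qD)$, the claim follows.
\end{proof}

The case $e=0$ of the claim shows that $T$ has fraction field $K(t)$. Its normalization $\overline T$ is finite over $T$ by excellence. It therefore suffices to prove that $S\subseteq\overline T$, for then $S$ is a finite $T$-module.

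Let $v$ be the valuation attached to a height one prime of $\overline T$. Let $0\ne z\in R(jD)t^j$ with $j\ge1$, and fix $0\ne z_1\in R(D)t$. Write $q=aj+b$ with $0\le b<j$. By the claim, $cz^az_1^b\in T$, so that
$$v(c)+av(z)+bv(z_1)\ge0.$$
As $q\to\infty$, we have $a\to\infty$ while $b$ stays bounded. Hence $v(z)\ge0$. This holds for all such $v$, so $z\in\overline T$.
\end{proof}

\section{Class groups and fundamental groups}
In this section, we bound divisor classes and coverings by realizing them inside $\add M$. In Section 4 we will need bounds which hold on all small birational models at once, so we begin with the following notion.

\begin{defn}
A \emph{small local extension} of $R$ is a normal local ring $O$ with $R\subseteq O\subseteq K$, essentially of finite type over $R$, such that every localization of $O$ at a height one prime equals $R_\p$ for a height one prime $\p$ of $R$. We denote the set of these primes $\p$ by $\Sigma(O)$.
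\end{defn}

We do not require $O$ to dominate $R$. Discarding the components outside $\Sigma(O)$ gives a surjection $\Cl(R)\to\Cl(O)$. We write $[E]_O$ for the image of the class of $E$. For a reflexive $R$-module $N$, put
$$N_O=\bigcap_{\p\in\Sigma(O)}N_\p\subseteq N_K .$$
This is the reflexive hull of $N\otimes_RO$. The functor $N\mapsto N_O$ is additive, and it commutes with ${}^e(-)$ and with twisting by divisors.

Given divisors $D_1,\dots,D_r$, we write $D(u)=\sum u_iD_i$ for $u\in\Q^r$, and we set
$$H_O=\{u\in\Q^r\mid D(u)\text{ has class zero in }\Cl(O)\otimes\Q\}.$$

For strongly F-regular rings, divisorial ideals were realized as Frobenius summands in \cite{PS}, and such summands were counted in \cite{Mar,Po} to bound the torsion of the class group. We adapt this idea to the twists of $W$.

\begin{prop}\label{count}
Let $R$ be complete local and weakly FFRT, and let $M$ and $W$ be as in Proposition \ref{MW}. Put $n=\rank M$, $w=\rank W$ and $C=(n+1)^n$. Given divisors $D_1,\dots,D_r$, there is an integer $Q\ge1$ with the following property. Let $B=\Q^r\cap[-1/Q,1/Q]^r$. Then for every small local extension $O$, the set
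$$\{\,w[E]_O\mid E\text{ is a divisor whose class in $\Cl(O)\otimes\Q$ is that of $D(b)$ for some }b\in B\,\}$$
has at most $C$ elements.
\end{prop}

\begin{proof}
Choose $0\ne f\in R$ with $\dv f\ge\sum|D_i|$. Let $f^2$ split on $W$ at level $e_0$, and put $Q=p^{e_0}$.

\begin{cl}
If $E$ is as in the statement, then $W_O(-E)\in\add M_O$.
\end{cl}

\begin{proof}[Proof of Claim]
Choose $k\ge1$ such that $kb\in\Z^r$ and $[kE-D(kb)]_O=0$. Choose $0\neq c\in R$ with $\dv c\ge k|E|$. Let $c^2$ split on $W$ at level $e$, and put $q=p^e$ and $g=cf^q$. By \eqref{compose}, $g^2$ splits on $W$ at level $e_0+e$.

Write $Qq=ak+j$ with $0\le j<k$, and set $G=aD(kb)+jE$. Then
$$[G]_O=[QqE]_O\qquad\text{and}\qquad|G|\le q\dv f+\dv c=\dv g.$$
The inequality gives $gW\subseteq W(G)$ and $gW(G)\subseteq W$. So multiplication by $g^2$ on $W$ factors through $W(G)$, and $W$ is a direct summand of ${}^{e_0+e}(W(G))$. It follows that $W_O$ is a direct summand of
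$${}^{e_0+e}(W_O(G))\cong{}^{e_0+e}(W_O(QqE))=({}^{e_0+e}W_O)(E).$$
Twisting by $-E$ shows that $W_O(-E)$ is a summand of $({}^{e_0+e}W)_O\in\add M_O$.
\end{proof}

The completion $\widehat O$ is a normal domain, and $M_O\otimes_O\widehat O$ is a direct sum of at most $n$ indecomposable modules, each of positive rank. By the Krull-Schmidt theorem, $\add(M_O\otimes_O\widehat O)$ contains at most $(w+1)^n\le C$ isomorphism classes of rank $w$. The map $\Cl(O)\to\Cl(\widehat O)$ is injective. Hence the determinant classes $[\det W_O]-w[E]_O$ of the modules $W_O(-E)$ take at most $C$ values.
\end{proof}

\begin{cor}\label{walls}
In the situation of Proposition \ref{count}, the following hold.
\begin{enumerate}
\item There is an integer $h\ge1$ which annihilates the torsion subgroup of $\Cl(O)$ for every small local extension $O$.
\item As $O$ varies, only finitely many subspaces $H_O\subseteq\Q^r$ occur.
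\end{enumerate}
\end{cor}

\begin{proof}
(1) Taking $b=0$, we see that the group $w\Cl(O)_{\rm tors}$ has order at most $C$. So $h=w\cdot C!$ works.

(2) Identify the image of $\Z^r$ in $\Cl(O)\otimes\Q$ with $\Z^d$. We may assume that $d\geq1$. We obtain an integer $d\times r$ matrix $\pi$ of rank $d$ with kernel $H_O$. By Proposition \ref{count}, $\Z^d\cap\pi(B)$ has at most $C$ elements.

Let $\Delta\neq0$ be the absolute value of a maximal minor of $\pi$. The half-open parallelepiped spanned by the corresponding columns contains exactly $\Delta$ points of $\Z^d$. Divide each edge into $Q$ equal parts. One of the $Q^d$ resulting cells contains at least $\Delta/Q^d$ of these points. Subtracting one of them from all of them, we get at least $\Delta/Q^d$ points of $\Z^d\cap\pi(B)$. Hence $\Delta\le CQ^d$. The maximal minors of $\pi$ determine its kernel, so there are finitely many possibilities for $H_O$.
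\end{proof}

\begin{thm}\label{class}
Let $R$ be local and weakly FFRT. Then $\Cl(R)$ is the direct sum of a free abelian group of finite rank and a group of finite exponent.
\end{thm}

\begin{proof}
The asserted property passes to subgroups, and class groups inject under flat local homomorphisms of normal local domains. Replace $R$ by the completion of the strict henselization of $\widehat R$. By Remark \ref{basic} (1), it is still weakly FFRT. By Corollary \ref{walls} (1) with $O=R$, the torsion subgroup has finite exponent. It remains to show that $L=\Cl(R)/\Cl(R)_{\rm tors}$ is finitely generated.

Let $j:U\to\Spec R$ be the inclusion of the regular locus, and let $\ell\ne p$ be a prime. Gabber's finiteness theorem \cite[Exp.~XIII, Th\'eor\`eme 1.1.1]{ILO} says that higher direct images along a finite type morphism of quasi-excellent schemes preserve constructible sheaves of $\Z/\ell$-modules, for $\ell$ invertible. The group $H^2_{\text{\'et}}(U,\mu_\ell)$ is the stalk of $R^2j_*\mu_\ell$ at the closed point, so it is finite. Since $\Cl(R)=\Pic(U)$, the Kummer sequence shows that $L/\ell L$ is finite.

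Let $D_1,\dots,D_r$ be linearly independent in $L$. Let $L'$ be the intersection of $L$ with their $\Q$-span, viewed as a subgroup of $\Q^r$. By Proposition \ref{count}, $L'\cap B$ is finite. So $L'$ is discrete in $\mathbb R^r$, and $L'\cong\Z^r$. Since $L/L'$ is torsion-free, $L'/\ell L'$ injects into $L/\ell L$. This bounds $r$. Taking $r$ maximal gives $L=L'$.
\end{proof}

Next we turn to coverings. As in \cite{CST}, the trace map is used to compare Frobenius summands on the two sides of a covering.

\begin{thm}\label{pi1}
Let $R$ be complete local and weakly FFRT, with algebraically closed residue field $k$. Let $U$ be the regular locus of $\Spec R$, and let $M_1,\dots,M_s$ be as in Proposition \ref{MW}. Then $\pi_1^{\text{\rm\'et}}(U)$ is finite, and
$$|\pi_1^{\text{\rm\'et}}(U)|\le\sum_{i=1}^s(\rank M_i)^2 .$$
\end{thm}

\begin{proof}
It is enough to bound the degree $d$ of a connected finite \'etale Galois covering of $U$. Let $\Gamma$ be its Galois group, and let $R'$ be the normalization of $R$ in its function field. Then $R'$ is a complete local normal domain with residue field $k$, finite over $R$ and \'etale in codimension one. Write $N'=N_{R'}$, as in Remark \ref{basic} (3), and put $r_i=\rank M_i$ and $w=\rank W$.

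Choose $R$-linear maps $R'\to R^{d}\to R'$ whose composite is multiplication by some $0\ne c\in R$. Then multiplication by $c$ on $W'$ factors $R$-linearly through $W^{\oplus d}$. The element $c$ splits on $W$ at some level $e$, and hence on $W'$ by Remark \ref{basic} (3). So $W'$ is an $R$-module summand of $({}^eW)^{\oplus d}$. Thus, as $R$-modules,
$$W'\cong\bigoplus_{i=1}^sM_i^{\oplus a_i},\qquad\text{and so}\qquad dw=\sum_ia_ir_i .$$
The theorem now follows from the next claim.

\begin{cl}
$a_i\le r_iw$ for every $i$.
\end{cl}

Let $J\subseteq\Hom_{R'}(M_i',W')$ consist of the maps $\phi$ such that $\psi\phi\in\rad\End_{R'}(M_i')$ for every $R'$-linear map $\psi:W'\to M_i'$. After decomposing both modules into indecomposable $R'$-modules, $J$ consists of the matrices none of whose entries is an isomorphism. Since $k$ is algebraically closed, the endomorphism ring of an indecomposable module has residue field $k$. Hence $\Hom_{R'}(M_i',W')/J$ is a $k$-vector space of dimension at most $r_iw$.

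Choose $R$-linear maps $\phi_l:M_i\to W'$ and $\psi_l:W'\to M_i$, for $1\le l\le a_i$, with $\psi_j\phi_l=\delta_{jl}\id$. Extend $\phi_l$ to an $R'$-linear map $\phi_l':M_i'\to W'$. The group $\Gamma$ acts semilinearly on $M_i'$ with invariants $M_i$. Let $\Tr=\sum_{\gamma\in\Gamma}\gamma:M_i'\to M_i$. The map
$$M_i'\to\Hom_R(R',M_i),\qquad x\mapsto(a\mapsto\Tr(ax))$$
is an isomorphism, since both sides are reflexive and it is an isomorphism on the \'etale locus. By adjunction, $\psi_j=\Tr\circ\,\psi_j'$ for an $R'$-linear map $\psi_j':W'\to M_i'$.

We show that the $\phi'_l$ are linearly independent modulo $J$. Suppose that $\phi'=\sum c_l\phi_l'\in J$, where $c_l\in R$ and some $c_j$ is a unit. Then $\theta=\psi_j'\phi'$ lies in $\rad\End_{R'}(M_i')$. Conjugation by $\Gamma$ preserves the radical, so $\sum_\gamma\gamma\theta\gamma^{-1}$ lies in it too. But this $R'$-linear map sends $x\in M_i$ to $\Tr(\theta(x))=c_jx$. It therefore equals the unit $c_j\id$, a contradiction. This proves the claim.
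\end{proof}

\begin{rem}
The bound is sharp. Let $R=k[[x_1,\dots,x_n]]^\Gamma$, where $\Gamma\subseteq\GL_n(k)$ has order prime to $p$ and contains no pseudo-reflections. The $M_i$ can be taken among the modules of covariants of the irreducible representations of $\Gamma$ \cite{SV}. The right-hand side is then at most $|\Gamma|$, which is the order of the fundamental group.
\end{rem}

\section{Finite generation of Cox rings}
Finite generation for each single divisor does not in general imply finite generation for several divisors. We bridge this gap by studying asymptotic orders of vanishing. Their piecewise linearity is closely tied to finite generation, as is known from \cite{CL,ELMNP}.

A function $\sigma:\Q^r\to\Q$ is \emph{sublinear} if $\sigma(x+y)\le\sigma(x)+\sigma(y)$ and $\sigma(ax)=a\sigma(x)$ for rational $a\ge0$. For seminorms, the following lemma is due to Thurston \cite{Th}. We include a proof because our functions are not symmetric.

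\begin{lem}\label{thurston}
A sublinear function $\sigma$ with $\sigma(\Z^r)\subseteq\Z$ is the maximum of finitely many integral linear forms.
\end{lem}

\begin{proof}
Let $x\in\Z^r$ and $y\in\Q^r$. The function $k\mapsto\sigma(y+kx)-k\sigma(x)$ is non-increasing for $k\ge0$ and bounded below by $-\sigma(-y)$. For integers $k$, its values have bounded denominators. It is therefore eventually constant, and we call its final value $\sigma_x(y)$.

The function $\sigma_x$ is sublinear and integer-valued on $\Z^r$. It satisfies $\sigma_x\le\sigma$ and $\sigma_x(x)=\sigma(x)$. It is also linear along $x$, that is, $\sigma_x(y+ax)=\sigma_x(y)+a\sigma_x(x)$ for all $y$ and all $a\in\Q$. If $\sigma$ is linear along $z$, then so is $\sigma_x$, and $\sigma_x(z)=\sigma(z)$.

Apply this construction first to $x$, and then successively to the standard basis vectors. The result is an integral linear form $\ell\le\sigma$ with $\ell(x)=\sigma(x)$. There are only finitely many integral linear forms $\ell\le\sigma$, since they satisfy $-\sigma(-y)\le\ell(y)\le\sigma(y)$.
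\end{proof}

Until the end of the proof of Proposition \ref{fan}, let $R$ be complete local and weakly FFRT, and fix divisors $D_1,\dots,D_r$. Let $v:K^\times\to\Z$ be a valuation, possibly trivial, which is nonnegative on $R$. For $u\in\Q^r$, define
$$\sigma_v(u)=\inf\{v(z)/m\mid m\ge1,\ mu\in\Z^r,\ 0\ne z\in R(D(mu))\}.$$
By taking powers of $z$, we may restrict $m$ to the multiples of any fixed integer. Theorem \ref{single} then shows that the infimum is attained, namely at one of finitely many homogeneous algebra generators. The function $\sigma_v:\Q^r\to\Q$ is sublinear.

\begin{lem}\label{local}
Let $u\in\Q^r$, and let $h$ be as in Corollary \ref{walls}. Then there are a small local extension $O$ with $u\in H_O$ and a linear form $\ell$ on $H_O$ such that:
\begin{enumerate}
\item $\ell(H_O\cap\Z^r)\subseteq\frac1h\Z$;
\item for each $u'\in H_O$, one has $\sigma_v(u+\epsilon u')=\ell(u+\epsilon u')$ for all sufficiently small rational $\epsilon\ge0$.
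\end{enumerate}
\end{lem}

\begin{proof}
Choose $m$ and $z\in R(D(mu))$ with $v(z)=m\sigma_v(u)$. Put $G=D(mu)+\dv z\ge0$ and
$$A=\bigcup_{j\ge0}z^{-j}R(D(jmu))=\bigcup_{j\ge0}R(jG)=\bigcap_{\p}R_\p ,$$
where $\p$ runs over the height one primes which are not components of $G$. By Theorem \ref{single}, $A$ is a finitely generated normal $R$-algebra. Its localizations at height one primes are exactly the rings $R_\p$ in this intersection (see \cite[Theorem 12.3]{Mat}). By the choice of $z$, the valuation $v$ is nonnegative on $A$.

Let $\n=\{a\in A\mid v(a)>0\}$ and $O=A_\n$. Then $O$ is a small local extension. The valuation $v$ is nonnegative on $O$ and vanishes on its units.

Let $u'\in H_O$. There are $k\ge1$ and $g\in K^\times$ such that $ku'\in\Z^r$ and
$$E=D(ku')+\dv g$$
has no component in $\Sigma(O)$. Set $\ell(u')=v(g)/k$. For fixed $k$, the element $g$ is unique up to a unit of $O$. Hence $\ell$ is well defined and linear. If $u'\in\Z^r$, we may take $k=h$, which proves (1).

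We have $R(D(jku'))=g^jR(jE)\subseteq g^jO$ for all $j\geq1$, so $\sigma_v\ge\ell$ on $H_O$. Since $G$ has no component in $\Sigma(O)$, we also have $u\in H_O$ and $\ell(u)=v(z)/m=\sigma_v(u)$.

Each component of $E$ is either a component of $G$ or corresponds to a height one prime of $A$ not contained in $\n$. So there is $a\in A\setminus\n$ such that $E+\dv a+jG\ge0$ for some $j\geq1$. This says that $agz^j\in R(D(ku'+jmu))$. Hence
$$\sigma_v(ku'+jmu)\le v(g)+jv(z)=\ell(ku'+jmu).$$
The nonnegative convex function $\epsilon\mapsto(\sigma_v-\ell)(u+\epsilon u')$ thus vanishes at $0$ and at $k/(jm)$. It therefore vanishes in between, which proves (2).
\end{proof}

By Corollary \ref{walls} (2), there is a finite set of rational hyperplanes through the origin of $\mathbb R^r$ such that every $H_O\ne\Q^r$ lies in one of them. We add the coordinate hyperplanes, and call the connected components of the complement \emph{chambers}. The chambers do not depend on $v$.

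\begin{prop}\label{fan}
For every $v$, the function $\sigma_v$ is linear on the rational points of the closure of each chamber.
\end{prop}

\begin{proof}
Lemma \ref{local} with $\epsilon=0$ shows that $h\sigma_v$ is integer-valued on $\Z^r$. By Lemma \ref{thurston}, $\sigma_v$ is the maximum of finitely many distinct rational linear forms. We use this expression to extend it to $\mathbb R^r$.

Suppose that $\sigma_v$ is not linear on some chamber. The chamber is connected, so two of these forms both attain the maximum at some point of it. The locus where they both do so is a rational polyhedral cone, and the chamber is open. Hence we can take this point $u$ to be rational. Choose $u'\in\Q^r$ on which the two forms differ. Then
$$\sigma_v(u+\epsilon u')+\sigma_v(u-\epsilon u')>2\sigma_v(u)\qquad\text{for all }\epsilon>0.$$
Now apply Lemma \ref{local} to $u$. Since $u\in H_O$ lies in a chamber, $H_O=\Q^r$. Part (2) of the lemma, applied to $\pm u'$, contradicts this inequality. So $\sigma_v$ is linear on each chamber, and by continuity on its closure.
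\end{proof}

We can now prove the main result.

\begin{thm}\label{cox}
Let $R$ be an F-finite normal domain which has FFRT or, more generally, is weakly FFRT. Then for any divisors $D_1,\dots,D_r$, the $R$-algebra
$$\cR=\cR(D_1,\dots,D_r)=\bigoplus_{u\in\Z^r}R(D(u))t^u\subseteq K[t_1^{\pm1},\dots,t_r^{\pm1}]$$
is finitely generated.
\end{thm}

\begin{proof}
First assume that $R$ is complete local. Choose $u_1,\dots,u_k\in\Z^r$ so as to include generators of the closure of each chamber, as well as the standard basis vectors and their negatives. Let $T\subseteq\cR$ be generated by the algebras $\bigoplus_{m\ge0}R(D(mu_j))t^{mu_j}$ for $1\le j\le k$. By Theorem \ref{single}, $T$ is finitely generated over $R$. Its fraction field is $K(t_1,\dots,t_r)$. As before, it is enough to show that $\cR$ lies in the normalization $\overline T$.

Let $\tilde v$ be the valuation attached to a height one prime of $\overline T$. Put $v=\tilde v|_K$, and let $\mu$ be the linear form with $\mu(u)=\tilde v(t^u)$. Since $\tilde v$ is nonnegative on $T$, we have $\sigma_v(u_j)+\mu(u_j)\ge0$ for all $j$. By Proposition \ref{fan}, $\sigma_v+\mu\ge0$ on all of $\Q^r$. Thus, for $0\ne z\in R(D(u))$,
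$$\tilde v(zt^u)=v(z)+\mu(u)\ge\sigma_v(u)+\mu(u)\ge0 .$$
Hence $\cR\subseteq\overline T$.

In general, let $\m$ be a maximal ideal of $R$. Then $\cR\otimes_R\widehat{R_\m}$ is the algebra attached to the pull-backs of the $D_i$, so it is finitely generated. By faithful flatness, $\cR_\m$ is finitely generated over $R_\m$. Choose a finitely generated $R$-subalgebra $T\subseteq\cR$ which contains the $R(\pm D_i)t_i^{\pm1}$ and satisfies $T_\m=\cR_\m$. Since $\cR$ is integrally closed, we may replace $T$ by its normalization.

Choose $0\ne f\in R$ with $\dv f\ge\sum|D_i|$. Then $T_f=\cR_f$. If $\q$ is a height one prime of $T$ with $\cR\not\subseteq T_\q$, then $f\in\q$ and $\q\cap R\not\subseteq\m$. There are thus only finitely many such $\q$, and some $g\in R\setminus\m$ lies in all of them. It follows that $T_g=\cR_g$. So $\cR$ is finitely generated in a neighborhood of every closed point of $\Spec R$, and hence is finitely generated.
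\end{proof}

By a \emph{small modification} of $R$ we mean a projective birational morphism $Y\to\Spec R$ such that $Y$ is normal and there is no exceptional divisor.

\begin{cor}\label{small}
Let $R$ be local and weakly FFRT. Then $R$ has only finitely many small modifications up to isomorphism over $R$, and at least one of them is $\Q$-factorial.
\end{cor}

\begin{proof}
By Theorem \ref{class}, there are divisors $D_1,\dots,D_r$ spanning $\Cl(R)\otimes\Q$. Taking the section ring of an ample divisor shows that every small modification has the form
$$Y_u=\Proj\bigoplus_{m\ge0}R(D(mu)),\qquad u\in\Z^r.$$
By Theorem \ref{cox}, $\cR$ has finitely many homogeneous generators $z_1,\dots,z_k$. Each $Y_u$ is covered by the spectra of some of the finitely many subrings $\cR[1/\prod_{i\in I}z_i]_0$ of $K$, where $I\subseteq\{1,\dots,k\}$. A birational model is determined by its local rings, so only finitely many $Y_u$ occur.

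Each $Y_u$ is covered by spectra of rings $\bigcup_jR(jG)$ with $G\sim D(mu)$ effective, as in the proof of Lemma \ref{local}. So it is a small modification on which $D(u)$ is $\Q$-Cartier. For each small modification $Y$, the vectors $u$ such that $D(u)$ is $\Q$-Cartier on $Y$ form a subspace of $\Q^r$. These finitely many subspaces cover $\Q^r$, so one of them is $\Q^r$. The corresponding $Y$ is $\Q$-factorial.
\end{proof}

\section{Projective varieties and surface singularities}
In this section, we translate the preceding results into geometric obstructions to FFRT.

\begin{thm}\label{mds}
Let $R=\bigoplus_{n\ge0}R_n$ be a Noetherian normal graded domain of dimension at least two, where $R_0=k$ is an algebraically closed field of characteristic $p>0$. Assume that $R$ has FFRT, and put $X=\Proj R$.
\begin{enumerate}
\item The group $\Cl(X)$ and the Cox ring of $X$ are finitely generated. In particular, if $X$ is $\Q$-factorial, then it is a Mori dream space in the sense of \cite{HK}.
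\item The \'etale fundamental group of the regular locus of $X$ is finite.
\end{enumerate}
\end{thm}

\begin{proof}
Some Veronese subring of $R$ has the form $R'=\bigoplus_{j\ge0}H^0(X,jA)$ with $A$ an ample Cartier divisor. It is weakly FFRT by Remark \ref{basic} (2). Let $\m$ be its graded maximal ideal.

(1) We have $\Cl(X)/\Z[A]\cong\Cl(R')\cong\Cl(R'_\m)$. By Theorem \ref{class}, this group has no nonzero divisible subgroup, and hence neither has $\Cl(X)$. On the other hand, the algebraically trivial classes form a divisible subgroup of $\Cl(X)$, and the quotient by this subgroup is finitely generated by the N\'eron-Severi theorem \cite[Chapter 6]{La}. Thus $\Cl(X)$ is finitely generated.

Let $E_1,\dots,E_r$ generate $\Cl(X)$, and let $D_i$ be the cone over $E_i$ in $\Spec R'$. Then
$$\cR(D_1,\dots,D_r)=\bigoplus_{(u,j)\in\Z^r\times\Z}H^0\Bigl(X,\sum_iu_iE_i+jA\Bigr).$$
By Theorem \ref{cox}, this algebra is finitely generated over $R'$, and hence over $k$. The Cox ring of $X$ is a quotient of it.

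(2) Let $X'$ be the normalization of $X$ in a connected finite \'etale covering of its regular locus. The section ring of the pull-back of $A$ to $X'$ is a normal graded domain, finite over $R'$ and \'etale in codimension one. Its completion is a normal domain. By purity of the branch locus, it gives a connected \'etale covering, of the same degree, of the regular locus of $\Spec\widehat{R'_\m}$. This degree is bounded by Theorem \ref{pi1}.
\end{proof}

\begin{eg}
The nef and pseudo-effective cones of a Mori dream space are rational polyhedral. Hence the following varieties have no section ring with FFRT, for any ample divisor and any $p$.

(i) The moduli spaces $\overline M_{0,n}$ with $n\ge10$. Their pseudo-effective cones are not polyhedral by \cite{CLTU}.

(ii) K3 surfaces of Picard number $22$, and in particular all unirational K3 surfaces. If the nef cone were rational polyhedral, the reflections in $(-2)$-classes would generate a subgroup of finite index in the isometry group of the Picard lattice. By Nikulin \cite{Ni}, this is impossible for an even hyperbolic lattice of rank at least $20$. This complements the results of \cite{Mal} on K3 surfaces which are not unirational.
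\end{eg}

We next consider surface singularities, which need not be graded.

\begin{prop}\label{tree}
Let $R$ be complete local of dimension two and weakly FFRT, with algebraically closed residue field. Let $Y\to\Spec R$ be a resolution whose reduced exceptional divisor $E$ has simple normal crossings. Then the components of $E$ are rational, and the dual graph of $E$ has no cycles.
\end{prop}

\begin{proof}
Let $P\subseteq\Pic(Y)$ consist of the classes of degree zero on all components of $E$. Since the intersection matrix is negative definite, $P$ injects into $\Cl(R)$. By Theorem \ref{class}, $hP$ is finitely generated for some $h\ge1$.

Since $\dim E\le1$, line bundles on $E$ lift to all its infinitesimal neighborhoods, and hence to $Y$. Thus $P\to\Pic^0(E)$ is surjective. The group $\Pic^0(E)$ is the group of points of a semiabelian variety, so it is divisible. It is therefore a quotient of $hP$. Being finitely generated and divisible, it is zero. The dimension of this semiabelian variety is the sum of the genera of the components plus the first Betti number of the dual graph.
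\end{proof}

For instance, cusp singularities never have FFRT.

Let $(X,x)$ be a point on a normal complex algebraic surface. Choose a model of $(X,x)$ over a finitely generated $\Z$-subalgebra $A\subseteq\C$, with normal geometric fibers. For a closed point $s\in\Spec A$, let $R_s$ be the completed local ring of the geometric fiber over $s$ at the marked point.

\begin{thm}\label{surface}
The following conditions are equivalent.
\begin{enumerate}
\item $(X,x)$ is log terminal.
\item $R_s$ has FFRT for all closed points $s$ in a dense open subset of $\Spec A$.
\item $R_s$ has FFRT for a Zariski dense set of closed points $s\in\Spec A$.
\end{enumerate}
\end{thm}

\begin{proof}
The conditions are unchanged if we enlarge $A$ or pass to an \'etale neighborhood of $x$. Recall that the log terminal surface singularities are the quotient singularities. These are exactly the normal surface singularities whose link has finite fundamental group \cite{Br}.

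If (1) holds, then $(X,x)$ and some $(\C^2/\Gamma,0)$, with $\Gamma$ a finite linear group, have a common \'etale neighborhood. For general $s$, we get $R_s\cong k[[x_1,x_2]]^\Gamma$ with $p\nmid|\Gamma|$. This ring has FFRT by \cite{SV}. So (1) implies (2), and (2) clearly implies (3).

Suppose that (1) fails. Then the link is a closed $3$-manifold with infinite fundamental group. Every such manifold has a finite covering with positive first Betti number (see \cite{AFW}). After passing to an \'etale neighborhood of $x$, this covering is induced by a finite morphism $(X',x')\to(X,x)$ of normal surfaces which is \'etale away from $x$.

Take a resolution of $(X',x')$ whose exceptional divisor has simple normal crossings. The first Betti number of the link of $x'$ is twice the sum of the genera of the exceptional curves plus the first Betti number of the dual graph \cite{Mu}. So there is an exceptional curve of positive genus or a cycle in the graph.

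Spread out these data over $A$. For general $s$, we obtain a finite extension $R_s\subseteq R_s'$ of complete normal local domains, \'etale in codimension one, such that $R'_s$ has a resolution with the same genera and dual graph. By Proposition \ref{tree}, $R_s'$ does not have FFRT. By Remark \ref{basic} (3), neither does $R_s$. So (3) fails.
\end{proof}

Our arguments leave the following questions open.

\begin{ques}
\begin{enumerate}
\item Does (3) imply (1) in Theorem \ref{surface} for normal $\Q$-Gorenstein singularities of higher dimension?
\item Does Theorem \ref{mds} remain true if one assumes only that the sheaves $F^e_*\mathcal O_X$ have finitely many indecomposable summands up to isomorphism?
\end{enumerate}
\end{ques}

\section{Appendix: Rationality of F-jumping exponents}
Let $\widetilde\tau(\a^t)$ be the big test ideal of a nonzero ideal $\a\subseteq R$. A real number $t>0$ is an \emph{F-jumping exponent} of $\a$ if $\widetilde\tau(\a^t)\ne\widetilde\tau(\a^{t-\epsilon})$ for all small $\epsilon>0$. Takagi and Takahashi \cite{TT} proved that these exponents are discrete for homogeneous ideals in strongly F-regular graded rings with finite graded F-representation type, and they raised the problem of rationality. In that graded setting, rationality follows from the work of Jeffries, N\'u\~nez-Betancourt and Quinlan-Gallego \cite{JNQ}. Theorem \ref{cox} removes both the grading and the F-regularity.

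\begin{thm}
Let $R$ be an F-finite normal domain which has FFRT or, more generally, is weakly FFRT. Then the F-jumping exponents of every nonzero ideal of $R$ are rational and have no accumulation points.
\end{thm}

\begin{proof}
Let $K_R$ be a canonical divisor. By Theorem \ref{cox}, the $\Z$-graded algebra $\cR(-K_R)$ is finitely generated. Hence so is its nonnegative part $\bigoplus_{j\ge0}R(-jK_R)$. By \cite[Theorem B]{CEMS}, finite generation of this algebra implies that the F-jumping exponents of every ideal are rational and without limit points. That paper has the standing assumption that a dualizing complex satisfies $F^!\omega^\bullet\cong\omega^\bullet$. This holds on the members of a finite affine open covering of $\Spec R$, which suffices because big test ideals commute with localization.
\end{proof}

\end{document}
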